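\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\im}{\mathrm i}
\newcommand{\df}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Mixing for the damped stochastic Schr\"odinger equation]
{Mixing for the weakly damped cubic Schr\"odinger equation with degenerate
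white noise on compact manifolds of dimension at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation with linear damping and
additive white-in-time noise on an arbitrary closed manifold of dimension
$d\le3$. For every positive damping, we prove that there is exactly one
invariant measure in the energy space and that it attracts all solutions at a
stretched exponential rate. It suffices to force finitely many modes, which
depend neither on the damping nor on the strength of the noise. On the torus,
$d+1$ Fourier modes are enough. The main tool is an $L^2$-theory for the
linearized equation, obtained from smooth spectral cut-offs.
\end{abstract}
\maketitle

\section{Introduction}

We study the long time behaviour of the damped stochastic Schr\"odinger equation
\begin{equation}\label{NLS}
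\left\{\begin{aligned}
\df u(t)&=\big(\im\Delta u(t)-\im|u(t)|^2u(t)-\gamma u(t)\big)\df t+\df W(t),
\qquad t>0,\\
u(0)&=x,
\end{aligned}\right.
\end{equation}
in the energy space $H^1(M)$. Here $M$ is a closed Riemannian manifold of
dimension $d\le3$, the damping $\gamma>0$ is arbitrary, and $W$ is a spatially
regular Wiener process. We have two model situations in mind:
\begin{itemize}
\item $M$ is a flat torus and $W$ acts on a few Fourier modes;
\item $M$ is arbitrary and $W$ acts on a fixed number of eigenfunctions of
$\Delta$.
\end{itemize}

Our aim is to decide whether \eqref{NLS} has a unique statistical equilibrium
when $\gamma$ is small. For the cubic equation on an interval, Debussche and
Odasso \cite{DO} proved uniqueness of the invariant measure and polynomial
mixing. They need a number of forced modes that depends on the damping and on
the size of the noise. In higher dimensions, invariant measures were
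constructed on $\R^d$ in \cite{Kim,EKZ}, and on surfaces, for multiplicative
noise, in \cite{BFZ2}. Brze\'zniak, Ferrario and Zanella \cite{BFZ1} proved
uniqueness on $\R^d$, $d\le3$, for sufficiently large damping. For bounded
random forces, which are not white in time, Chen, Xiang, Zhang and Zhao
\cite{CXZZ} obtained exponential mixing on the circle. We know of no earlier
uniqueness result for \eqref{NLS} with $d\ge2$ and small damping.

For the two-dimensional Navier--Stokes system and other parabolic equations,
Hairer and Mattingly \cite{HM,HM2} showed that a fixed finite set of forced
modes suffices. Their method uses parabolic smoothing and moment bounds for the
linearized flow, and neither is available for \eqref{NLS}. On a general
three-manifold there is a more basic obstacle. The Strichartz estimates of
Burq, G\'erard and Tzvetkov \cite{BGT} miss the space $L^2_tL^\infty_x$ by a
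logarithm. Uniqueness of $H^1$-solutions is therefore proved in
\cite{BGT,BHW2} by an argument of Yudovich type, which gives no bound for the
linearized flow.

Our Galerkin approximations follow Brze\'zniak, Hornung and Weis \cite{BHW}.
They replace sharp spectral projections by smooth functions of the operator.
These are selfadjoint, so they preserve the cancellations behind the
conservation laws, and by Gaussian heat kernel bounds they also act well on
$L^q$. Strichartz estimates are applied afterwards, to solutions obtained by
compactness. We use such cut-offs to construct solutions of the linearized equation. Up to the
damping, the $L^2$-norm of a solution $w$ of that equation changes only through
the quartic form
\begin{equation}\label{introQ}
\Ima\int\!\!\int_M u^2\,\overline w^{\,2}.
\end{equation}
The available estimates do not make this integral absolutely convergent. We put
a smooth cut-off on each factor and differentiate with respect to its scale.
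After an integration by parts in time, the derivative falls only on $u$, and
the $L^q$-bounds of the cut-offs make the result summable over all scales. As a
consequence, the flow is Lipschitz in $L^2$ on bounded sets of $H^1$. Moreover,
high frequency perturbations decay like $e^{-\gamma t}$, however small $\gamma$
is. The remaining part of a perturbation can be removed by a small shift of the
noise. This leads to our main result.

\begin{Theorem}\label{Main}
Let $\gamma>0$ and let Assumption \ref{Ass} hold. Then \eqref{NLS} has exactly
one invariant probability measure $\mu$ on $H^1(M)$. There are
$C,c,\vartheta>0$ such that
\begin{equation}\label{rate}
\Big|\E f(u(t))-\int f\df\mu\Big|\le C\big(1+\|x\|_{H^1}\big)e^{-ct^\vartheta}
\end{equation}
for all $x\in H^1(M)$, $t\ge0$ and all $1$-Lipschitz functions
$f:L^2(M)\to[-1,1]$. Moreover, $\E f(u(t))\to\int f\df\mu$ for every bounded
function $f$ which is continuous in the norm of $H^1(M)$.
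\end{Theorem}

In the two model situations we obtain the following statements. The $B_k$ are
independent standard complex Brownian motions.

\begin{Corollary}\label{CorTorus}
Let $M=(\R/2\pi\mathbb Z)^d$, $d\le3$, and let $\mathcal K\subset\mathbb Z^d$
be a finite set such that $\mathcal K-\mathcal K$ generates the group
$\mathbb Z^d$. For example, $\mathcal K$ may consist of $0$ and the $d$ unit
vectors. Let $W=\sum_{k\in\mathcal K}c_ke^{\im k\cdot y}B_k$ with $c_k\neq0$.
Then the conclusions of Theorem \ref{Main} hold for every $\gamma>0$.
\end{Corollary}

\begin{Corollary}\label{CorMan}
Let $M$ be a closed connected manifold of dimension $d\le3$ and let $(\psi_k)$
be an orthonormal eigenbasis of $-\Delta$ with eigenvalues
$\lambda_1\le\lambda_2\le\dots$. There is a number $m$, depending only on $M$,
with the following property. If $W=\sum_kc_k\psi_kB_k$, where
$\sum_k|c_k|^2(1+\lambda_k)^3<\infty$ and $c_k\ne0$ for $k\le m$, then the
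conclusions of Theorem \ref{Main} hold for every $\gamma>0$.
\end{Corollary}

We have not optimized $\vartheta$, and we do not prove exponential mixing. The
rate \eqref{rate} is proved for the $L^2$-metric, whereas the convergence in
$H^1$ is qualitative.

Several other ideas are borrowed. Our treatment of \eqref{introQ} is a normal
form argument, related to the modified energies of \cite{OV,PTV}. Commutators
with the heat flow were used by Isett and Oh \cite{IO} for the Euler equations.
Deriving compactness from an energy identity is Ball's method \cite{Ball}.
Couplings built from controls for the linearized equation go back to Shirikyan
\cite{Shi} and to Kuksin, Nersesyan and Shirikyan \cite{KNS}. In
\cite{LWXZZ,CXZZ} they were combined with asymptotic compactness to treat
dispersive equations with bounded noise. The use of Brownian oscillations to
produce new directions follows Mattingly and Pardoux \cite{MP}, and the algebra
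of these directions on the torus appears in Sarychev's work \cite{Sar}.

Sections 2 and 3 contain the assumptions and the examples. In Section 4 we
estimate the quartic form. In Section 5 we solve the linearized and the
nonlinear equation by Galerkin approximation. Section 6 describes the
difference of two nearby solutions and shows how to control it. Theorem
\ref{Main} is proved in Section 7. The appendix lists the known linear
estimates that we use.

\section{Notation and Assumptions}

Throughout, $M$ is a smooth, compact, connected Riemannian manifold without
boundary of dimension $d\le3$. Functions are complex valued, $\|\cdot\|_q$ is
the norm of $L^q(M)$, and $\ip fg=\Real\int_Mf\bar g$. We put $A=1-\Delta$ and
$\|f\|_{H^\sigma}=\|A^{\sigma/2}f\|_2$. We often use the embeddings
\[
H^1\hookrightarrow L^6,\qquad L^{6/5}\hookrightarrow H^{-1},\qquad
W^{1,3/2}\hookrightarrow H^{1/2}\hookrightarrow L^3,\qquad
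H^2\hookrightarrow L^\infty .
\]
Unless we say otherwise, constants depend only on $M$, $\gamma$ and the law
of $W$.

Fix $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$. We use the
smooth cut-offs
\[
S_j=\chi(4^{-j}A),\qquad \rho_j=S_j-S_{j-1}\quad(j\ge0,\ S_{-1}:=0),\qquad
f^s=e^{-sA}f\quad(s>0).
\]
They are selfadjoint contractions on every $H^\sigma$ and commute with complex
conjugation. Superscripts $s,\sigma,\tau,\eps$ on a function on $M$ always
refer to the heat semigroup.

Let $F(u)=|u|^2u$. Derivatives are taken in the real sense. If we set
\[
\Phi(u_1,u_2)w=(|u_1|^2+|u_2|^2)w+u_1u_2\bar w,
\]
then $F(u_1)-F(u_2)=\Phi(u_1,u_2)(u_1-u_2)$ and $F'(u)=\Phi(u,u)$. The operator
$\Phi(u_1,u_2)$ is symmetric for $\ip\cdot\cdot$, and
\begin{equation}\label{Phi}
\ip{\Phi(u_1,u_2)w}{\im w}=\Ima\int_Mu_1u_2\bar w^2,\qquad
\|\Phi(u_1,u_2)w\|_{H^{-1}}\lesssim(\|u_1\|_6^2+\|u_2\|_6^2)\|w\|_2 .
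\end{equation}

\begin{Assumption}\label{Ass}
\begin{itemize}
\item[i)] $W=\sum_{l\ge1}e_l\beta_l$ with independent standard real Brownian
motions $\beta_l$ and $\sum_l\|e_l\|_{H^3}^2<\infty$. All but finitely many
$e_l$ may vanish.
\item[ii)] There is a smooth map
$\phi=(\phi_1,\dots,\phi_m):M\to\mathbb C^m\setminus\{0\}$ such that
$\phi(y)\ne e^{\im\theta}\phi(y')$ for all $y\ne y'$ and $\theta\in\R$.
Moreover, $G:=\operatorname{span}_{\mathbb C}\{\phi_1,\dots,\phi_m\}$ is
contained in $\operatorname{span}_\R\{e_l:l\ge1\}$.
\end{itemize}
\end{Assumption}

\begin{Definition}
A \emph{solution} of \eqref{NLS} is an adapted process whose paths are almost
surely weakly continuous in $H^1$ and satisfy the integrated form of
\eqref{NLS} in $H^{-1}$. We denote it by $u^x$. For $h\in C([0,T];G)$, we
denote by $u^{x,h}$ the solution with the additional drift
$e^{-\gamma t}h(t)\df t$.
\end{Definition}

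Let $L=\im\partial_t-A$. For a compact interval $I$ and $\sigma\in\{0,1\}$, let
$X^\sigma(I)$ be the space of weakly continuous $w:I\to H^\sigma$ with
\[
\|w\|_{X^\sigma}=\|w\|_{L^\infty(I;H^\sigma)}
+\|Lw\|_{L^\infty(I;H^{\sigma-1})}<\infty .
\]
Let $Z(I)=X^1(I)+C^{1/3}(I;H^3)$, with the usual norm of a sum. The paths of
solutions belong to $Z(I)$. Indeed, for $I=[t_0,t_1]$ and $\zeta=W-W(t_0)$,
\begin{equation}\label{inZ}
L(u-\zeta)=A\zeta+F(u)-(1+\im\gamma)u+\im e^{-\gamma t}h\in L^\infty(I;L^2).
\end{equation}

\section{Examples}

We check Assumption \ref{Ass} ii) in the two model situations. Part i) is clear
in both.

\begin{proof}[Proof of Corollary \ref{CorTorus}]
Take $\phi(y)=(e^{\im k\cdot y})_{k\in\mathcal K}$. If
$\phi(y)=e^{\im\theta}\phi(y')$, then $(k-k')\cdot(y-y')\in2\pi\mathbb Z$ for
all $k,k'\in\mathcal K$. The differences generate $\mathbb Z^d$, so $y=y'$.
\end{proof}

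\begin{proof}[Proof of Corollary \ref{CorMan}]
Take a smooth embedding of $M$ into a Euclidean space. Its eigenfunction
expansion converges in $C^1$, and embeddings form an open set in $C^1$. Hence
the eigenfunctions $\psi_1,\dots,\psi_m$ belonging to a suitable finite number
of eigenspaces separate points. Since $\psi_1$ is a nonzero constant, we can
take $\phi=(\psi_1,\dots,\psi_m)$.
\end{proof}

\section{Smooth cut-offs and the quartic form}

This section is deterministic, and $I=[t_0,t_1]$ has length at most $1$. The
constants do not depend on $I$. For $0<s\le1$ we define
\[
a_w(s)=s^{1/8}\|w^{s/2}\|_3,\qquad
b_u(s)=s^{1/8}\big(\|u^{s/2}\|_\infty+\|A^{1/2}u^{s/2}\|_3\big).
\]
Let $\|w\|_B$ and $\|u\|_{B^1}$ be the norms of $a_w$ and $b_u$ in
$L^4((0,1),\df s/s)$. Lemma \ref{Heat} gives
\begin{equation}\label{ab}
\begin{aligned}
\|w^s\|_3+s^{\frac12}\|\nabla w^s\|_3&\lesssim s^{-\frac18}a_w(s),\\
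\|u^s\|_\infty+\|\nabla u^s\|_3
+s^{\frac12}\big(\|\nabla u^s\|_\infty+\|Au^s\|_3\big)+s\|\nabla Au^s\|_3
&\lesssim s^{-\frac18}b_u(s).
\end{aligned}
\end{equation}
The functions $s^{-1/8}a_w(s)$ and $s^{-1/8}b_u(s)$ are nonincreasing. Hence
\begin{equation}\label{sup}
a_w(s)^4\lesssim\int_0^sa_w(\sigma)^4\frac{\df\sigma}\sigma,\qquad
b_u^*(s)^4:=\sup_{\sigma\le s}b_u(\sigma)^4
\lesssim\int_0^sb_u(\sigma)^4\frac{\df\sigma}\sigma .
\end{equation}
We also have
\begin{equation}\label{emb}
\|u\|_8\lesssim\|u\|_{B^1}\lesssim\|A^{1/2}u\|_B .
\end{equation}
To see this, write $u^s=e^{-A}u+\int_s^1Au^\sigma\df\sigma$. The first
inequality follows from $\|Au^\sigma\|_8\lesssim\sigma^{-15/16}b_u(\sigma)$.
The second follows from
$\|Au^\sigma\|_\infty\lesssim\sigma^{-9/8}a_{A^{1/2}u}(\sigma)$ and Hardy's
inequality.

For functions of time and $0<\eps\le1$ we put
\[
[w]_\eps^4=\int_I\int_0^\eps a_{w(t)}(s)^4\frac{\df s}s\df t,\qquad
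\{u\}_\eps^4=\int_I\int_0^\eps b_{u(t)}(s)^4\frac{\df s}s\df t .
\]
The first Lemma is obtained as in \cite{BGT}, by adding up Strichartz estimates
on short intervals.

\begin{Lemma}\label{Str}
\begin{itemize}
\item[a)] For $w\in X^0(I)$,
\begin{equation}\label{StrB}
[w]_1^4\lesssim\int_I\big(\|w\|_2^4+\|Lw\|_{H^{-1}}^4\big)\df t
+\|w(t_0)\|_{H^{-1/4}}^4 .
\end{equation}
In particular, $[w]_1\lesssim\|w\|_{X^0}$ and $\{u\}_1\lesssim\|u\|_Z$.
\item[b)] For $v\in X^1([0,1])$, we have
$\|S_jv\|_{L^2(0,1;L^\infty)}\lesssim\sqrt{j+1}\,\|v\|_{X^1}$.
\end{itemize}
\end{Lemma}

\begin{proof}
\emph{ad a).} By Lemma \ref{Heat},
$\|(\rho_jw)^s\|_3\lesssim(1+4^js)^{-1}\|\rho_jw\|_3$. Young's inequality for
sequences then gives $\|w\|_B^4\lesssim\sum_j2^{-j}\|\rho_jw\|_3^4$. Let
$J\subset I$ be an interval with $|J|\le2^{-j}$, and let $t_J\in J$. By Lemma
\ref{Semi}, Duhamel's formula and H\"older's inequality,
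\[
2^{-j}\|\rho_jw\|_{L^4(J;L^3)}^4\lesssim2^{-j}\|\rho_jw(t_J)\|_2^4
+\int_J\|\rho_jLw\|_{H^{-1}}^4\df t .
\]
If $|I|<2^{-j}$, we take $J=I$ and $t_J=t_0$. Otherwise we split $I$ into
intervals $J$ with $2^{-j-1}\le|J|\le2^{-j}$ and let $t_J$ minimize
$\|\rho_jw\|_2$ on $J$. The first term on the right is then at most
$2\int_J\|\rho_jw\|_2^4\df t$. Summing over $J$ and $j$ proves \eqref{StrB}.
The bound for $\{u\}_1$ follows from \eqref{emb} and $H^3\hookrightarrow B^1$.

\emph{ad b).} The same splitting and the second estimate in Lemma \ref{Semi}
give
\[
\|\rho_jv\|_{L^2(0,1;L^\infty)}^2\lesssim
\int_0^1\big(4^j\|\rho_jv\|_2^2+\|\rho_jLv\|_2^2\big)\df t .
\]
The sum of the right-hand sides over $j$ is $\lesssim\|v\|_{X^1}^2$. Now use
the Cauchy--Schwarz inequality.
\end{proof}

The next Lemma will justify all energy identities.

\begin{Lemma}\label{Comm}
Let $u\in H^1\cap B^1$, $w,z\in L^2\cap B$ and $0<s\le1$. Then
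\begin{itemize}
\item[a)] $\|Au^s\|_3\,\|F(u)^s-F(u^s)\|_{3/2}\lesssim b_u^*(s)^4$;
\item[b)] $|\ip{F'(u)w^s}z-\ip{F'(u)w}{z^s}|\lesssim
b_u^*(s)^2\|w\|_B\|z\|_B$.
\end{itemize}
\end{Lemma}

\begin{proof}
\emph{ad a).} Differentiating $e^{-(s-\sigma)A}F(u^\sigma)$ in $\sigma$, we get
\[
F(u)^s-F(u^s)=\int_0^se^{-(s-\sigma)A}
\big[2F(u^\sigma)+F''(u^\sigma)(\nabla u^\sigma,\nabla u^\sigma)\big]\df\sigma,
\]
where the gradients are contracted with the metric. By \eqref{ab}, the bracket
has $L^{3/2}$-norm $\lesssim\sigma^{-3/8}b_u(\sigma)^3$, and
$\|Au^s\|_3\lesssim s^{-5/8}b_u(s)$.

\emph{ad b).} For a smooth function $g$,
\[
\int_Mg\,(w^s\bar z-w\bar z^s)=\int_0^s\int_M\nabla g\cdot
\big(w^\sigma\nabla\bar z^{s-\sigma}-\bar z^{s-\sigma}\nabla w^\sigma\big)
\df\sigma .
\]
By \eqref{ab}, this is $O(s^{1/4}\|\nabla g\|_3\|w\|_B\|z\|_B)$. The same holds
with $\bar w$ in place of $w$. The coefficients $g$ of $F'(u^s)$ satisfy
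$\|\nabla g\|_3\lesssim s^{-1/4}b_u(s)^2$. This proves b) with $F'(u^s)$ in
place of $F'(u)$.

By symmetry, it remains to estimate
\[
\ip{(F'(u)-F'(u^s))w^s}z=\int_0^s\ip{f_\sigma}z\df\sigma,\qquad
f_\sigma=F''(u^\sigma)(Au^\sigma,w^s).
\]
We write $z=z^\sigma+\int_0^\sigma Az^\tau\df\tau$ and integrate by parts once.
Since $\sigma\le s$, \eqref{ab} yields
\[
|\ip{f_\sigma}z|\lesssim\sigma^{-\frac18}
\big(\|f_\sigma\|_{3/2}+\sigma^{\frac12}\|\nabla f_\sigma\|_{3/2}\big)\|z\|_B
\lesssim\sigma^{-\frac78}s^{-\frac18}b_u(\sigma)^2\|w\|_B\|z\|_B .
\]
Integration over $\sigma\in(0,s)$ finishes the proof.
\end{proof}

We come to the central estimate. For $u_1,u_2\in Z(I)$ and $w_1,w_2\in X^0(I)$,
let
\[
Q_{I,\eps}(u_1,u_2,w_1,w_2)=\int_I\int_Mu_1u_2\,\overline{w_1^\eps w_2^\eps}
\df t .
\]

\begin{Prop}\label{Quartic}
The limit $Q_I=\lim_{\eps\to0}Q_{I,\eps}$ exists, and for $0<\eps\le1$
\begin{equation}\label{Q}
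|Q_I-Q_{I,\eps}|\lesssim\{u_1\}_\eps\{u_2\}_\eps[w_1]_\eps[w_2]_\eps
+\eps^{1/12}\|u_1\|_Z\|u_2\|_Z\|w_1\|_{X^0}\|w_2\|_{X^0}.
\end{equation}
\end{Prop}

\begin{proof}
\emph{Step 1.} We may assume that $u_k=v_k+\zeta_k$, where $v_k\in X^1$,
$\zeta_k\in C^{1/3}(I;H^3)$ and $w_k\in X^0$ have norm at most $1$. Since
$\{\zeta_k\}_\eps\lesssim\eps^{1/8}$, it suffices to prove \eqref{Q} with the
right-hand side
\[
\omega(\eps)=\{v_1\}_\eps\{v_2\}_\eps[w_1]_\eps[w_2]_\eps+\eps^{1/12}.
\]
By Lemma \ref{Str}, $\omega(\eps)\to0$ as $\eps\to0$. We extend $\zeta_k$ by
$\zeta_k(t_1)$ to $t>t_1$ and define
\[
\tilde\zeta_k(s,t)=\frac1s\int_t^{t+s}\zeta_k(t')\df t',\qquad
\tilde u_k=v_k^s+\tilde\zeta_k,\qquad
q(s)=\int_I\int_M\tilde u_1\tilde u_2\,\overline{w_1^sw_2^s}\df t .
\]
We have $\|\tilde\zeta_k\|_\infty\lesssim1$ and
$\|\partial_s\tilde\zeta_k\|_\infty+\|\partial_t\tilde\zeta_k\|_\infty
\lesssim s^{-2/3}$. Hence, at each time,
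\[
\|u_1u_2-\tilde u_1\tilde u_2\|_3\lesssim\int_0^s
\big(\sigma^{-\frac34}b_{v_1}b_{v_2}+\sigma^{-\frac58}(b_{v_1}+b_{v_2})
+\sigma^{-\frac23}\big)\df\sigma ,
\]
where $b_{v_k}=b_{v_k}(\sigma)$. We multiply by
$\|w_1^s\|_3\|w_2^s\|_3\lesssim s^{-1/4}a_{w_1}(s)a_{w_2}(s)$ and integrate
over $I$. H\"older's inequality, \eqref{sup} and Lemma \ref{Str} give
\begin{equation}\label{qQ}
|q(s)-Q_{I,s}|\lesssim\omega(s).
\end{equation}

\emph{Step 2.} Let $\mathcal D=\partial_s-\im\partial_t$. Then
\begin{equation}\label{key}
\mathcal D\,\overline{w_k^s}=\overline{(Lw_k)^s},\qquad
\mathcal D\tilde u_k=-2Av_k^s-(Lv_k)^s+\mathcal D\tilde\zeta_k .
\end{equation}
The point is that $Aw_k^s$ does not occur in the first identity. We have
\[
q'(s)=\int_I\int_M\mathcal D\big(\tilde u_1\tilde u_2\overline{w_1^sw_2^s}\big)
\df t+\im\Big[\int_M\tilde u_1\tilde u_2\overline{w_1^sw_2^s}\Big]_{t_0}^{t_1}.
\]
Lemmas \ref{Heat} and \ref{Str} and the bounds of Step 1 give
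\begin{gather*}
\|\tilde u_k\|_{L^\infty(I;L^\infty)}\lesssim s^{-\frac14},\qquad
\|\tilde u_k\|_{L^4(I;L^\infty)}\lesssim s^{-\frac18},\\
\|(Lw_k)^s\|_2\lesssim s^{-\frac12},\qquad
\|(Lv_k)^s\|_\infty+\|\mathcal D\tilde\zeta_k\|_\infty\lesssim s^{-\frac34}.
\end{gather*}
So the boundary term is $O(s^{-1/2})$, the terms with $(Lw_k)^s$ are
$O(s^{-3/4})$, and the terms with $(Lv_k)^s$ or $\mathcal D\tilde\zeta_k$ are
$O(s^{-7/8})$. By \eqref{ab}, the term with $Av_1^s$ is bounded by
\[
2\int_I\|Av_1^s\|_3\|\tilde u_2\|_\infty\|w_1^s\|_3\|w_2^s\|_3\df t
\lesssim\frac1s\int_I(b_{v_1}b_{v_2}a_{w_1}a_{w_2})(s)\df t+s^{-\frac78}.
\]
The term with $Av_2^s$ is symmetric. H\"older's inequality now yields
$\int_0^\eps|q'(s)|\df s\lesssim\omega(\eps)$. Together with \eqref{qQ}, this
proves both assertions.
\end{proof}

The form $Q_I$ is real multilinear. If $w_1,w_2\in L^\infty(I;H^1)$, it equals
the Lebesgue integral $\int_I\int_Mu_1u_2\overline{w_1w_2}\df t$.

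\begin{Corollary}\label{Weak}
Let $u_{1,n},u_{2,n}$ be bounded in $Z(I)$ and let $w_{1,n},w_{2,n}$ be bounded
in $X^0(I)$. Suppose that one of the four sequences tends to zero weakly in
$L^2$ at every $t\in I$. Then, for every $\eps\in(0,1]$,
\[
\limsup_n|Q_I(u_{1,n},u_{2,n},w_{1,n},w_{2,n})|\lesssim
\limsup_n\,\{u_{1,n}\}_\eps\{u_{2,n}\}_\eps[w_{1,n}]_\eps[w_{2,n}]_\eps .
\]
If in addition one of the sequences is constant, the left-hand side is zero.
\end{Corollary}

\begin{proof}
The embedding $H^1\hookrightarrow L^2$ and the operators
$e^{-sA}:L^2\to L^\infty$ are compact. So $Q_{I,s}\to0$ along the sequence for
each $s>0$, by dominated convergence. Apply \eqref{Q} with $s\le\eps$ in place
of $\eps$, and let first $n\to\infty$ and then $s\to0$. For the last assertion,
let $\eps\to0$.
\end{proof}

\section{The Galerkin Approximation}

\subsection{The linear equation}
For $u_1,u_2\in Z(I)$ and $h\in C(I;L^2)$ we consider
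\begin{equation}\label{Lin}
\partial_tw=\im\Delta w-\im\Phi(u_1,u_2)w+h .
\end{equation}
We write $\|h\|=\sup_t\|h(t)\|_2$. If $u_1=u^x$ and $u_2=u^{x',h}$, then
$w=e^{\gamma t}(u_2-u_1)$ solves \eqref{Lin}.

\begin{Prop}\label{Linear}
Let $I=[t_0,t_1]$ with $|I|\le1$, and let $t_*\in\{t_0,t_1\}$. Suppose that
$\|u_1\|_Z,\|u_2\|_Z\le E$, where $E\ge1$.
\begin{itemize}
\item[a)] Every solution $w\in X^0(I)\cap L^\infty(I;H^1)$ of \eqref{Lin}
satisfies
\begin{gather}
\|w(t_1)\|_2^2-\|w(t_0)\|_2^2=2\Ima Q_I(u_1,u_2,w,w)+2\int_I\ip hw\df t,
\label{mass}\\
\sup_I\|w\|_2+\|h\|\le\exp(CE^{38})\big(\|w(t_*)\|_2+\|h\|\big).\label{Lip}
\end{gather}
\item[b)] Let $u_1=u_2=u$. For every $\xi\in L^2$ there is a unique solution
$w\in X^0(I)$ with $w(t_*)=\xi$. It satisfies \eqref{mass} and \eqref{Lip}. If
$z\in X^0(I)$ solves \eqref{Lin} with $h=0$, then
\begin{equation}\label{dual}
\ip{w(t_1)}{\im z(t_1)}-\ip{w(t_0)}{\im z(t_0)}=\int_I\ip h{\im z}\df t .
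\end{equation}
\end{itemize}
\end{Prop}

\begin{proof}
\emph{ad a).} Since $\partial_tw\in L^\infty(I;H^{-1})$, we may test the
equation with $w$. Then \eqref{Phi} gives \eqref{mass} on every subinterval.

Let $J\subset I$ be an interval and $m_J=\sup_J\|w\|_2+\|h\|$. By \eqref{Phi},
$\|w\|_{X^0(J)}\lesssim E^2m_J$. We use Proposition \ref{Quartic}, Lemma
\ref{Str} and $\|w^\eps\|_3\lesssim\eps^{-1/4}\|w\|_2$. They show that the
oscillation of $\|w\|_2^2$ on $J$ is at most
\[
C\big(|J|\eps^{-1/2}E^2+\{u_1\}_1\{u_2\}_1E^4+\eps^{1/12}E^6\big)m_J^2,
\]
where $\{u_k\}_1$ is taken over $J$. We choose $\eps=cE^{-72}$ and require
$|J|\le c'E^{-38}$ and $\{u_k\}_1^4\le c'E^{-8}$. For small $c$ and $c'$, the
oscillation is then at most $m_J^2/4$. Hence $m_J\le2(\|w(t)\|_2+\|h\|)$ for
every $t\in J$. The quantity $\{u_k\}_1^4$ is additive in the interval and is
$O(E^4)$ on $I$. So $I$ is a union of $O(E^{38})$ admissible intervals, and
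\eqref{Lip} follows.

\emph{ad b).} As in \cite{BHW}, we put the cut-off on both sides of the
operator and solve
\[
\partial_tw_n=\im\Delta w_n-\im S_nF'(u)S_nw_n+h,\qquad w_n(t_*)=\xi .
\]
This is a bounded perturbation of the free equation in $L^2$. Since $S_n$ is
selfadjoint, $w_n$ satisfies \eqref{mass} with $Q_I(u,u,S_nw_n,S_nw_n)$.
Moreover, $\|S_nw_n\|_{X^0}\le\|w_n\|_{X^0}$. The proof of a) therefore gives
\eqref{Lip} uniformly in $n$. By the Arzel\`a--Ascoli Theorem, a subsequence
converges weakly in $L^2$ at every time. For $g\in H^1$ we have
$F'(u)S_ng\to F'(u)g$ in $L^2$. Hence the limit is a solution in $X^0(I)$, and
it satisfies \eqref{Lip}.

Now let $w,z$ be any solutions in $X^0(I)$, with forces $h$ and $0$. Then
\begin{align*}
\partial_t\ip{w^s}{\im z}&=\ip{F'(u)w^s}z-\ip{F'(u)w}{z^s}+\ip h{\im z^s},\\
\tfrac12\partial_t\|w^s\|_2^2&=\ip{F'(u)w}{(\im w^s)^s}+\ip{h^s}{w^s}.
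\end{align*}
By \eqref{sup} and Lemma \ref{Str}, $b^*_u(s)\to0$ in $L^4(I)$ as $s\to0$,
while $\|w\|_B,\|z\|_B\in L^4(I)$. Thus Lemma \ref{Comm} b) turns the first
identity into \eqref{dual}. In the second identity, the same Lemma allows us to
replace $\ip{F'(u)w}{(\im w^s)^s}$ by $\ip{F'(u)w^s}{\im w^s}$. In view of
\eqref{Phi}, this gives \eqref{mass}. Finally, uniqueness follows from
\eqref{dual} on subintervals, because $z$ can be prescribed at either endpoint.
\end{proof}

On longer intervals we concatenate solutions. By uniqueness, the whole sequence
$w_n$ converges. So $w$ is measurable if $u$ is random.

\subsection{The nonlinear equation}
We define
\[
\En(u)=1+\tfrac12\|u\|_{H^1}^2+\tfrac14\|u\|_4^4,\qquad\V=\En^{1/4},\qquad
\Psi(u)=2\gamma-\tfrac\gamma2\|u\|_4^4+\tfrac12\sum_l\En''(u)(e_l,e_l).
\]
Then $\En'(u)=Au+F(u)$ and
$\|u\|_{H^1}^{1/2}\lesssim\V(u)\lesssim1+\|u\|_{H^1}$. The maps $\Psi:L^4\to\R$
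and $\En':L^4\to H^{-3}$ are continuous.

\begin{Prop}\label{WP}
Let $x\in H^1$ and $h\in C([0,T];G)$.
\begin{itemize}
\item[a)] There is a unique solution $u=u^{x,h}$, and uniqueness holds path by
path. The quantity $\E\sup_{t\le T}\V(u(t))$ is bounded for bounded $x$ and
$h$. The paths of $u$ are continuous in $H^1$, and
\begin{equation}\label{Ito}
\df\En(u)=\big(\Psi(u)-2\gamma\En(u)\big)\df t
+\ip{\En'(u)}{e^{-\gamma t}h\df t+\df W}.
\end{equation}
\item[b)] Let $h=0$. There are random variables
$Y_k\ge1+\|W-W(k)\|_{C^{1/3}([k,k+1];H^3)}$ such that
\begin{equation}\label{Lyap}
\V(u(t))\le e^{-\gamma t/2}\V(x)+Y_k\quad(k\le t\le k+1),\qquad
\E e^{cY_k^2}\le C,
\end{equation}
with $c,C>0$ independent of $x$ and of $k=0,1,\dots$.
\end{itemize}
\end{Prop}

\begin{proof}
\emph{Step 1.} Uniqueness for a fixed path of $W$ follows from \eqref{inZ} and
Proposition \ref{Linear} a). Next we record a consequence of \eqref{Ito}. We
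have $\Psi\lesssim\En^{1/2}$ and $\|\En'(u)\|_{H^{-3}}\lesssim\En(u)^{3/4}$.
Since the fourth root is concave, \eqref{Ito} implies
\begin{equation}\label{dV}
\df\V(u)\le\big(-\tfrac\gamma2\V(u)+C+C\|h\|\big)\df t+\df N,
\end{equation}
where $N$ is a continuous martingale with $\df\langle N\rangle\le C\df t$.

\emph{Step 2.} Let $P_n=\mathbf 1_{[0,2\cdot4^n]}(A)$. In the range of $P_n$ we
solve
\[
\df u_n=\big(\im\Delta u_n-\im P_nF(u_n)-\gamma u_n+e^{-\gamma t}S_nh\big)\df t
+S_n\df W,\qquad u_n(0)=P_nx .
\]
The Hamiltonian part conserves $\En$. Hence \eqref{dV} holds for $u_n$ with
constants independent of $n$. So $u_n$ is global and
$\E\sup_{t\le T}\V(u_n(t))$ is bounded.

Fix a path of $W$. Along a subsequence that is bounded in $L^\infty(0,T;H^1)$,
the functions $u_n-S_nW$ are uniformly Lipschitz in $H^{-1}$. Such a
subsequence is relatively compact in $C([0,T];L^4)$, and its limit points solve
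the equation. By uniqueness, all such subsequences have the same limit.
Together with the moment bound, this shows that $(u_n)$ is Cauchy in
probability in $C([0,T];L^4)$. By Fatou's Lemma, the limit $u$ is a solution
and satisfies the moment bound.

\emph{Step 3.} We apply the It\^o formula to $\En(u^s)$. The Hamiltonian part
contributes
\[
-\int_0^t\ip{Au^s+F(u^s)}{\im(F(u)^s-F(u^s))}\df t' .
\]
The term with $Au^s$ tends to zero as $s\to0$, by Lemma \ref{Comm} a),
\eqref{sup} and Lemma \ref{Str}. The other term tends to zero because $F(u)^s$
and $F(u^s)$ converge boundedly to $F(u)$ in $L^2$. The remaining terms
converge to those of \eqref{Ito}, the stochastic integral uniformly in
probability. Hence \eqref{Ito} holds and $\En(u(t))$ is continuous in $t$.
Since $u$ is weakly continuous, it is continuous in $H^1$.

\emph{Step 4.} For $h=0$, \eqref{dV} gives
$\V(u(t))\le e^{-\gamma t/2}\V(x)+C+\int_0^te^{-\gamma(t-t')/2}\df N(t')$. The
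martingale $\int_0^te^{-\gamma(k-t')/2}\df N(t')$, $t\le k+1$, has quadratic
variation bounded uniformly in $k$. So its supremum has Gaussian tails. The
H\"older norm of $W-W(k)$ has Gaussian tails by Fernique's Theorem. This
proves b).
\end{proof}

By uniqueness, the solutions $u^x$ form a Markov family on $H^1$. We denote its
transition semigroup by $\mathcal P_t$. The energy identity has two further
consequences.

\begin{Lemma}\label{Defect}
Let $x_n\rightharpoonup x$ in $H^1$ and $h_n\to0$ in $C([0,T];G)$. Put
$u_n=u^{x_n,h_n}$ and $u=u^x$. Then, in probability,
\[
\sup_{t\le T}\|u_n(t)-u(t)\|_4\to0,\qquad
\sup_{t\le T}\Big|\|u_n(t)-u(t)\|_{H^1}^2
-e^{-2\gamma t}\|x_n-x\|_{H^1}^2\Big|\to0 .
\]
\end{Lemma}

\begin{proof}
The norms $\sup_t\|u_n(t)\|_{H^1}$ are bounded in probability. By \eqref{inZ}
and \eqref{Lip}, $u_n\to u$ in $C([0,T];L^2)$ in probability. Interpolation
gives the first assertion. We now write \eqref{Ito} for $e^{2\gamma t}\En$ and
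use the continuity of $\Psi$ and $\En'$ on $L^4$. This gives
\[
e^{2\gamma t}\|u_n(t)\|_{H^1}^2-\|x_n\|_{H^1}^2\to
e^{2\gamma t}\|u(t)\|_{H^1}^2-\|x\|_{H^1}^2
\]
uniformly on $[0,T]$, in probability. Since $u([0,T])$ is compact in $H^1$, we
also have $\sup_t|\ip{u_n(t)-u(t)}{Au(t)}|\to0$ in probability. Expanding the
squares gives the second assertion.
\end{proof}

\begin{Lemma}\label{Small}
Let $R,\eps>0$. For every sufficiently large $t_*$ there is $\eta>0$ such that,
for all $\|x\|_{H^1}\le R$, we have $\|u^x(t_*)\|_{H^1}\le\eps$ almost surely on
the event $\{\|W\|_{C^{1/3}([0,t_*];H^3)}\le\eta\}$. This event has positive
probability.
\end{Lemma}

\begin{proof}
Let $u=u^x$ and
$\mathcal I(t)=\int_0^t\ip{\En'(u)}{\df W}
+\frac12\sum_l\int_0^t\En''(u)(e_l,e_l)\df t'$.
By \eqref{Ito}, the function $\En(u)-\mathcal I$ is absolutely continuous with
derivative at most $-2\gamma(\En(u)-1)$. Hence
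\begin{equation}\label{EI}
\En(u(t))-1\le e^{-2\gamma t}\En(x)+2\sup_{[0,t]}|\mathcal I| .
\end{equation}
Put $v=u-W$ and $\Gamma(s,t)=\En(v(s)+W(t))-\En(u(s))$. By Taylor's formula,
the sums $\sum_i\Gamma(t_i,t_{i+1})$ over partitions of $[0,t]$ converge in
probability to $\mathcal I(t)$ as the mesh tends to zero.

Suppose that $\|u\|_{H^1}\le E$ on $[0,t]\subset[0,t_*]$ and that the H\"older
norm of $W$ is at most $\eta\le1$. In the next estimates, the constants depend
on $E$ and $t_*$. The function $v$ is bounded in $H^1$ and Lipschitz in
$H^{-1}$, hence $\frac34$-H\"older in $H^{-1/2}$. For $y$ in a bounded subset
of $H^1$, the embedding $W^{1,3/2}\hookrightarrow H^{1/2}$ gives
\[
|\En''(y)(f,g)|=|\ip f{Ag+F'(y)g}|\lesssim\|f\|_{H^{-1/2}}\|g\|_{H^3}.
\]
For $s_1<s_2<s_3\le t$, the quantity
$\Gamma(s_1,s_3)-\Gamma(s_1,s_2)-\Gamma(s_2,s_3)$ is an average of such terms
with $f=v(s_1)-v(s_2)$ and $g=W(s_3)-W(s_2)$. So it is
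$O(\eta|s_3-s_1|^{13/12})$. Also $|\Gamma(0,t)|\lesssim\eta$. Since $13/12>1$,
Young's sewing argument (see \cite{FH}, proof of Lemma 4.2) bounds all the sums
by $C\eta$. Thus $|\mathcal I(t)|\le C(E,t_*)\eta$. Almost surely, this
implication holds for all rational $t$, and hence for all $t$.

Choose $E$ with $E^2/2>1+\sup_{\|x\|_{H^1}\le R}\En(x)$. If
$2C(E,t_*)\eta\le1$, then \eqref{EI} and continuity show that
$\|u\|_{H^1}<E$ on $[0,t_*]$. The first assertion now follows from \eqref{EI},
if we choose first $t_*$ large and then $\eta$ small. Finally, $W$ is a centred
Gaussian variable in a separable subspace of $C^{1/3}([0,t_*];H^3)$, so its law
charges every ball about the origin.
\end{proof}

\section{Linearization and control}

Let $T\ge1$ be an integer, $x\in H^1$ and $u=u^x$. For $\xi\in L^2$ and
$h\in C([0,T];G)$, we denote by $w_{\xi,h}$ the solution of \eqref{Lin} on
$[0,T]$ with $u_1=u_2=u$ and $w(0)=\xi$. The next Proposition compares it with
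a difference quotient multiplied by $e^{\gamma t}$. What matters is that the
error is bounded independently of $T$ and of $h$.

\begin{Prop}\label{Asym}
There is a constant $K_1$, depending only on $M$ and $\gamma$, with the
following property. Let $x_n,x_n'\rightharpoonup x$ in $H^1$, with norms at
most $R$. Suppose that $r_n=\|x_n'-x_n\|_2>0$ and
$(x_n'-x_n)/r_n\rightharpoonup\xi$ in $L^2$. Let $h\in C([0,T];G)$ be
deterministic and put
\[
u_n=u^{x_n},\qquad u_n'=u^{x_n',r_nh},\qquad
w_n=e^{\gamma t}(u_n'-u_n)/r_n .
\]
Then $\Prob\big(\|w_n(T)-w_{\xi,h}(T)\|_2>e^{K_1(1+R^4)}\big)\to0$.
\end{Prop}

\begin{proof}
\emph{Step 1.} It suffices to prove the claim along a subsequence of any given
subsequence. So we may assume that the convergences of Lemma \ref{Defect} hold
almost surely for $u_n$ and $u_n'$. We fix such a path and write
$w=w_{\xi,h}$.

On each unit interval, $u_n$ and $u_n'$ are bounded in $Z$. The function $w_n$
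solves \eqref{Lin} with coefficients $u_n,u_n'$ and force $h$. By Proposition
\ref{Linear} a), it is bounded in $X^0$. Since $u_n,u_n'\to u$ in
$C([0,T];L^4)$, every weak limit point of $(w_n)$ solves the equation for $w$.
By uniqueness, $z_n=w_n-w$ tends to zero weakly in $L^2$ at every time.

Let $y_n=u_n-u$ and $y_n'=u_n'-u$. These sequences are bounded in
$L^\infty(0,T;L^6)$ and, by \eqref{emb}, in $L^4(0,T;L^8)$. By interpolation,
they tend to zero in $L^q(0,T;L^6)$ for all $q<\infty$. Hence
$Ly_n,Ly_n'\to0$ in $L^4(0,T;L^2)$. Moreover,
\[
Lz_n=-z_n+\big(\Phi(u_n,u_n')-F'(u)\big)w_n+F'(u)z_n\to0
\quad\text{in }L^4(0,T;H^{-1}).
\]
Here we used that multiplication by an $L^3$-function is compact from $L^2$ to
$H^{-1}$.

\emph{Step 2.} Let $\varrho(t)=\limsup_n\|z_n(t)\|_2^2$. This function is
bounded and $\varrho(0)\le1$. Let $k<T$ be an integer and $I=[k,t]$ with
$t\le k+1$. We apply \eqref{StrB} to $A^{1/2}y_n$, $A^{1/2}y_n'$ and $z_n$. By
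Step 1, Lemma \ref{Defect}, \eqref{emb} and Fatou's Lemma,
\[
\limsup_n\big(\{y_n\}_1+\{y_n'\}_1\big)\le CRe^{-\gamma k},\qquad
\limsup_n\,[z_n]_1^4\le C\int_k^t\varrho^2 ,
\]
where $C$ depends only on $M$. At each time,
$\|z_n\|_2^2=\|w_n\|_2^2-\|w\|_2^2+o(1)$. Subtracting the identities
\eqref{mass} for $w_n$ and $w$, we obtain
\begin{align*}
\|z_n(t)\|_2^2-\|z_n(k)\|_2^2
&=2\Ima\big(Q_I(u_n,u_n',w_n,w_n)-Q_I(u,u,w,w)\big)+o(1)\\
&=2\Ima Q_I(y_n,y_n',z_n,z_n)+o(1).
\end{align*}
Indeed, every mixed term contains a constant sequence and a weakly null
sequence, and so tends to zero by Corollary \ref{Weak}. The same Corollary now
yields
\[
\varrho(t)\le\varrho(k)+\theta_k\Big(\int_k^t\varrho^2\Big)^{1/2},\qquad
\theta_k=CR^2e^{-2\gamma k}.
\]
Therefore
$\varrho(t)^2\le(1+\theta_k)\big(\varrho(k)^2+\theta_k\int_k^t\varrho^2\big)$.
Gronwall's Lemma gives
$\varrho(k+1)^2\le\varrho(k)^2\exp(2\theta_k+\theta_k^2)$. Since
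$\sum_k(2\theta_k+\theta_k^2)\lesssim1+R^4$, the Proposition follows.
\end{proof}

Next we show that the linear part $w_{\xi,h}(T)$ can be made small. This is
where the separation property in Assumption \ref{Ass} ii) enters.

\begin{Prop}\label{Dense}
For every $x\in H^1$, almost surely, the set
$\{w_{0,h}(T):h\in C([0,T];G)\}$ is dense in $L^2$.
\end{Prop}

\begin{proof}
Put $\tau_j=4^{-j}$ and $\delta_jf(t)=f(t+\tau_j)-f(t)$. Time integrals that
contain $\delta_j$ are taken over $[0,1-\tau_j]$.

\emph{Step 1.} Almost surely, for all $\ell\in C([0,1];H^{-3})$
simultaneously,
\begin{equation}\label{osc}
2^j\int|\ip{\ell(t)}{\delta_jW(t)}|\df t\to
\sqrt{2/\pi}\int_0^1\Big(\sum_l\ip{\ell(t)}{e_l}^2\Big)^{1/2}\df t .
\end{equation}
To see this, first let $\ell$ be a deterministic step function. The mean of the
left-hand side converges to the right-hand side. Its variance is $O(\tau_j)$,
because increments over disjoint intervals are independent. The Borel--Cantelli
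Lemma gives \eqref{osc} for any countable family of step functions. In the same
way, $2^j\int\|\delta_jW\|_{H^3}\df t$ is almost surely bounded. Uniform
approximation proves the claim. From now on we fix a path with this property,
and constants may depend on it.

\emph{Step 2.} Let $z\in X^0([0,1])$, and let $\Pi(u)$ be a polynomial of
degree at most two in $u,\bar u$ with coefficients in $C^\infty(M)$. We claim:
\begin{equation}\label{claim}
\text{if $f(t)=\ip{z(t)}{\Pi(u(t))}$ is Lipschitz, then
$\ip{z(t)}{\Pi'(u(t))e_l}=0$ for all $t$ and $l$.}
\end{equation}
Define $\ell(t)$ by $\ip{\ell(t)}g=\ip{z(t)}{\Pi'(u(t))g}$. It is weakly
continuous in $L^{3/2}$, hence continuous in $H^{-3}$. With $v=u-W$ and
$t'=t+\tau_j$, we have
\begin{gather*}
\delta_jf(t)=\ip{\ell(t)}{\delta_jW(t)}+O(\tau_j^{2/3})+\mathcal R_j(t),\\
\mathcal R_j(t)=\ip{z(t')}{\Pi(v(t')+W(t'))}-\ip{z(t)}{\Pi(v(t)+W(t'))}.
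\end{gather*}
Since $\|v-S_{4j}v\|_3\lesssim\tau_j$, we may replace $v$ by $S_{4j}v$ in
$\mathcal R_j$ at the cost $O(\tau_j)$. Using
$\|\Pi(y)\|_{H^1}\lesssim(1+\|y\|_\infty)(1+\|y\|_{H^1})$, we get
\[
|\mathcal R_j(t)|\lesssim\tau_j
+\big(1+\|S_{4j}v(t)\|_\infty+\|S_{4j}v(t')\|_\infty\big)
\big(\|\delta_jz(t)\|_{H^{-1}}+\|\delta_jv(t)\|_2\big).
\]
Lemma \ref{Str} b) implies
\[
2^j\int|\mathcal R_j|\df t\lesssim2^{-j}+\sqrt{j+1}\,\kappa_j,\qquad
\kappa_j^2=4^j\int\big(\|\delta_jz\|_{H^{-1}}^2+\|\delta_jv\|_2^2\big)\df t .
\]
Both $y=v$ and $y=A^{-1/2}z$ belong to $L^2(0,1;H^1)\cap H^1(0,1;H^{-1})$. For
such $y$,
\[
4^j\int\|\delta_j\rho_ky\|_2^2\df t\lesssim4^{-|j-k|}
\int_0^1\big(\|\rho_ky\|_{H^1}^2+\|\rho_k\partial_ty\|_{H^{-1}}^2\big)\df t .
\]
Hence $\sum_j\kappa_j^2<\infty$, and so $\liminf_j\sqrt{j+1}\,\kappa_j=0$. Thus
the left-hand side of \eqref{osc} tends to zero along a subsequence. This
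proves \eqref{claim}.

\emph{Step 3.} Let $\varphi\in L^2$ satisfy $\ip{w_{0,h}(T)}\varphi=0$ for all
$h$. Let $z$ solve \eqref{Lin} with $u_1=u_2=u$, $h=0$ and $\im z(T)=\varphi$.
Consider the real vector space
\[
\mathcal N=\{g\in C^\infty(M):\ip{z(t)}g=0\text{ for all }t\in[0,1]\}.
\]
By \eqref{dual}, $G\subset\mathcal N$. Let $g\in\mathcal N$. Differentiating
$\ip zg=0$ gives $\ip z{F'(u)\im g}=\ip z{\im\Delta g}$, and the right-hand
side is Lipschitz in $t$. We apply \eqref{claim} twice. For $\psi,\psi'\in G$,
we obtain first $\ip z{F''(u)(\psi,\im g)}=0$ and then
$F'''(\psi,\psi',\im g)\in\mathcal N$. Since
$F'''(f_1,f_2,f_3)=2(f_1f_2\bar f_3+f_1\bar f_2f_3+\bar f_1f_2f_3)$, we conclude
that
\[
F'''(\psi,\psi',\im g)+F'''(\im\psi,\im\psi',\im g)
=8\,\im\Real(\psi\overline{\psi'})\,g\in\mathcal N .
\]

Let $\mathcal A$ be the set of continuous functions that multiply the
$L^2$-closure $\overline{\mathcal N}$ into itself. It is a uniformly closed real
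algebra with unit, and it contains all $\im\Real(\psi\overline{\psi'})$. In
particular it contains $\im|\phi|^2$ and $|\phi|^4$. By the Weierstrass Theorem
it contains $|\phi|^{-2}$, and therefore $\im$. Hence it contains the real and
imaginary parts of all $\phi_k\bar\phi_{k'}$. These separate points by
Assumption \ref{Ass} ii). The Stone--Weierstrass Theorem gives
$\mathcal A=C(M)$. Finally,
$1=\sum_k|\phi|^{-2}\bar\phi_k\phi_k\in\overline{\mathcal N}$, so
$\overline{\mathcal N}=L^2$. Thus $z(0)=0$, and $\varphi=0$ by uniqueness.
\end{proof}

\section{Construction of a coupling}

Our bound \eqref{Lip} for the Lipschitz constant is too large to have finite
moments. We therefore work with the logarithm of the distance between two
solutions.

Let $W,W'$ be two copies of the noise on a common probability space, with any
joint law. Let $u,u'$ be the solutions they drive, starting from $x\ne x'$, and
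let $Y_k,Y_k'$ be as in \eqref{Lyap}. Put $r=\|x'-x\|_2$ and $p=6\cdot38$. By
\eqref{inZ} and \eqref{Lyap},
$\|u\|_{Z([k,k+1])}\lesssim(e^{-\gamma k/2}\V(x)+Y_k)^6$. Let $T$ be an integer
and $h\in C([0,T];G)$. On the event
\begin{equation}\label{shift}
W'(t)=W(t)+r\int_0^te^{-\gamma t'}h(t')\df t'\qquad(0\le t\le T),
\end{equation}
iteration of \eqref{Lip} gives, with $K_0$ independent of $T$,
\begin{equation}\label{logLip}
\log\frac{\|u'(T)-u(T)\|_2}r\le\log(1+\|h\|)+K_0\big(\V(x)^p+\V(x')^p\big)
+K_0\sum_{k<T}(Y_k^p+Y_k'^p).
\end{equation}
We define
\[
U(x,x')=K\big(\V(x)^p+\V(x')^p\big),\qquad
\Xi(x,x')=\log\|x'-x\|_2+U(x,x').
\]
Here $K\ge4K_0$ is so large that, for all $x,x'$,
\begin{equation}\label{K}
\Xi\le2U,\qquad
1+K_1\big(1+(1+\|x\|_{H^1}+\|x'\|_{H^1})^4\big)\le\tfrac14U(x,x').
\end{equation}
By \eqref{Lyap}, for all large $T$,
\begin{equation}\label{U}
U(u(T),u'(T))\le\tfrac18U(x,x')+\Theta_1,\qquad
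\Theta_1=2^pK(Y_T^p+Y_T'^p),\qquad\E\Theta_1\le K_2,
\end{equation}
where $K_2$ is independent of $T$. We fix such an integer $T$ with
$\gamma T\ge K_2+3$. Constants may now depend on $T$. Put
\[
\Theta=\Theta_1+K_0\sum_{k<T}(Y_k^p+Y_k'^p),\qquad
D=\max\big\{\Xi(u(T),u'(T))-\Xi(x,x'),\,-\gamma T\big\}.
\]
By \eqref{Lyap}, $\E\exp(4\Theta^{1/p})\le C$, uniformly in $x,x'$ and in the
joint law of $W,W'$. From \eqref{logLip}, \eqref{K} and \eqref{U} we get
\begin{align}
D&\le\max\big\{\Theta+\log(1+\|h\|)-\tfrac12U(x,x'),\,-\gamma T\big\}
&&\text{on the event \eqref{shift}},\label{D1}\\
D&\le2\Theta+|\log r|&&\text{almost surely}.\label{D2}
\end{align}
We look for couplings which satisfy
\begin{equation}\label{drift}
\text{(i)}\quad\E\exp\big(|D|^{1/p}\big)\le C_*,\qquad\qquad
\text{(ii)}\quad\E D\le-1 .
\end{equation}
By \eqref{D1}, the synchronous coupling $W'=W$ always satisfies (i) if $C_*$ is
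large. It also satisfies (ii) when $U(x,x')>U_*$, for a suitable constant $U_*$
which we now fix.

\begin{Prop}\label{Couple}
There are $\delta,C_*>0$ such that for all $x,x'$ with $U(x,x')\le U_*$ and
$0<\|x'-x\|_2\le\delta$, some coupling $(W,W')$ satisfies \eqref{drift}.
\end{Prop}

\begin{proof}
Suppose not. Then there are pairs $(x_n,x_n')$ with $U\le U_*$ and
$0<r_n=\|x_n'-x_n\|_2\le1/n$ for which no coupling satisfies \eqref{drift} with
$C_*=n$. We pass to a subsequence such that the hypotheses of Proposition
\ref{Asym} hold, with $R\le1+\|x_n\|_{H^1}+\|x_n'\|_{H^1}$ for all $n$.

\emph{Step 1.} Let $\eps>0$. By Proposition \ref{Dense} and \eqref{Lip}, almost
surely some member $h$ of a fixed countable dense subset of $C([0,T];G)$
satisfies $\|w_{\xi,h}(T)\|_2\le1$. Hence there are deterministic controls
$h_0=0,h_1,\dots,h_J$ and a measurable partition $\Omega_0,\dots,\Omega_J$ with
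\[
\Prob(\Omega_0)\le\eps,\qquad
\|w_{\xi,h_i}(T)\|_2\le1\ \text{ on }\Omega_i\quad(1\le i\le J).
\]
Put $H=\max_i\|h_i\|$.

We expand the white noise $(\dot\beta_l)_l$ in an orthonormal basis of
$L^2(0,T;\ell^2)$. This writes $W|_{[0,T]}$ as a function of a sequence
$\mathbf g$ of independent standard Gaussian variables. Since
$G\subset\operatorname{span}_\R\{e_l\}$, the shift \eqref{shift} with $h=h_i$
corresponds to a translation $\mathbf g\mapsto\mathbf g+r\nu_i$ with
$\nu_i\in\ell^2$. Given $\eps'\in(0,\eps)$, we choose a partition
$C_0,\dots,C_J$ of $\R^{\mathbb N}$ into finite unions of boxes which involve
finitely many coordinates, such that
\[
\sum_i\Prob\big(\Omega_i\,\triangle\,\{\mathbf g\in C_i\}\big)\le\eps' .
\]

\emph{Step 2.} Define $\Lambda_n(\mathbf g)=\mathbf g+r_n\nu_i$ for
$\mathbf g\in C_i$. By the Cameron--Martin formula, translation by $r_n\nu_i$
changes the probability of a set by at most $r_n\|\nu_i\|_{\ell^2}$. The set
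$C_i\triangle(C_i+r_n\nu_i)$ has probability $O(r_n)$. So, uniformly in the
Borel set $S$,
\[
\Prob(\Lambda_n(\mathbf g)\in S)
=\sum_i\Prob\big(\mathbf g+r_n\nu_i\in S\cap(C_i+r_n\nu_i)\big)
=\Prob(\mathbf g\in S)+O(r_n).
\]
By maximal coupling, on an extension of the probability space there is a copy
$\mathbf g_n'$ of $\mathbf g$ such that the event
$\mathcal B_n=\{\mathbf g_n'\ne\Lambda_n(\mathbf g)\}$ has probability
$O(r_n)$. Let $W'$ be the noise built from $\mathbf g_n'$. On
$\{\mathbf g\in C_i\}\setminus\mathcal B_n$, relation \eqref{shift} holds with
$h=h_i$. By path by path uniqueness, $u'$ coincides there with the solution
$u^{x_n',r_nh_i}$ driven by $W$.

\emph{Step 3.} We apply Proposition \ref{Asym} to each of $h_1,\dots,h_J$.
Consider the event $\bigcup_{i\ge1}(\Omega_i\cap\{\mathbf g\in C_i\})$. On this
event, outside a set whose probability tends to zero,
\[
\|u'(T)-u(T)\|_2\le r_ne^{-\gamma T}\big(1+e^{K_1(1+R^4)}\big).
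\]
By \eqref{K} and \eqref{U}, this inequality implies $D\le-\gamma T+\Theta_1$.
On $\{\mathbf g\in C_0\}\setminus\mathcal B_n$ we have $D\le\Theta$ by
\eqref{D1}. On $\mathcal B_n$ we use \eqref{D2}. The remaining event has
probability at most $\eps'+o(1)$, and there $D\le\Theta+\log(1+H)$. The
Cauchy--Schwarz inequality gives
\[
\limsup_n\E D\le-\gamma T+K_2+C\sqrt\eps+C\big(1+\log(1+H)\big)\sqrt{\eps'},
\]
with $C$ independent of $\eps$ and $\eps'$. We choose first $\eps$ and then
$\eps'$ so that the right-hand side is at most $-2$. By \eqref{D1} and
\eqref{D2}, we also have
\[
\E\exp(|D|^{1/p})\le C(H)+C\,\Prob(\mathcal B_n)^{1/2}\exp(|\log r_n|^{1/p}),
\]
which is bounded in $n$. So \eqref{drift} holds with $C_*=n$ for large $n$, a
contradiction.
\end{proof}

It remains to iterate these couplings.

\begin{proof}[Proof of Theorem \ref{Main}]
\emph{Step 1.} We define a Markov chain $(X_k,X_k')$ on $H^1\times H^1$, each
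component of which has transition kernel $\mathcal P_T$. On the set
$\{U\le U_*,\ -\infty<\Xi\le\log\delta\}$ we use a coupling from Proposition
\ref{Couple}. Elsewhere we use the synchronous coupling. The conditions
\eqref{drift} are Borel conditions on $(x,x')$ and on the joint law of
$(u(T),u'(T))$. So this law can be chosen as a universally measurable function
of $(x,x')$, and the chain exists; see \cite{BS}, Propositions 7.49 and 7.45.

Let $\Xi_k=\Xi(X_k,X_k')$ and let $D_k$ be the variable $D$ of the step from $k$
to $k+1$. On the diagonal we put $D_k=-\gamma T$. Given the past
$\mathcal F_k$, the bound (i) holds in every state. The bound (ii) holds
outside the set
\[
\mathcal C=\{U\le U_*,\ \Xi>\log\delta\}.
\]
Let $\mathcal M_k=\sum_{j<k}(D_j-\E[D_j|\mathcal F_j])$, and let $N_k$ count the
visits to $\mathcal C$ before time $k$. Then
\begin{equation}\label{walk}
\Xi_k\le\Xi_0+\mathcal M_k-k+CN_k .
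\end{equation}
By (i), $\|D_j\|_{L^q(\Prob)}\le Cq^p$ for $q\ge2$. Burkholder's inequality
gives $\|\mathcal M_k\|_{L^q(\Prob)}\le Cq^{p+1}\sqrt k$. Optimizing in $q$, we
obtain, for every initial state,
\begin{equation}\label{mart}
\Prob(\mathcal M_k>\lambda)\le C\exp\big(-c(\lambda/\sqrt k)^{1/(p+1)}\big).
\end{equation}

\emph{Step 2.} We show that $N_\infty$ has exponential tails. By \eqref{mart},
there is an integer $n_0$ with
$\Prob(\sup_k(\mathcal M_k-k)>n_0)\le\frac12$ for every initial state. Apply
\eqref{walk} up to the first visit to $\mathcal C$. It shows that a chain
starting in $\{\Xi\le\log\delta-n_0\}$ never visits $\mathcal C$ with
probability at least $\frac12$.

Outside $\mathcal C$, (ii) and $D\ge-\gamma T$ imply
$\Prob(D\le-\frac12)\ge(2\gamma T)^{-1}$. So from $\{\Xi\le\log\delta\}$, the
chain reaches $\{\Xi\le\log\delta-n_0\}$ in $2n_0$ steps with probability at
least $(2\gamma T)^{-2n_0}$.

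Finally, a chain starting in $\mathcal C$ is synchronous until it enters
$\{\Xi\le\log\delta\}$. This set contains all pairs from a small $H^1$-ball
about the origin, and $\mathcal C$ is bounded. By Lemma \ref{Small}, the chain
enters it within a fixed number of steps with probability bounded below.

Thus there are $n_1$ and $p_1>0$ such that, from any point of $\mathcal C$,
with probability at least $p_1$ the chain does not visit $\mathcal C$ after
time $n_1$. The strong Markov property yields
$\Prob(N_\infty>n)\le Ce^{-cn}$ for every initial state.

\emph{Step 3.} Let $\vartheta=1/(2p+2)$. If $U(x,x')\le k/8$, then
$\Xi_0\le k/4$. In this case \eqref{walk}, \eqref{mart} and Step 2 give
\[
\Prob\big(\|X_k-X_k'\|_2>e^{-k/4}\big)\le Ce^{-ck^\vartheta}.
\]
Hence, for $f$ as in \eqref{rate} and all $x,x'\in H^1$,
\begin{equation}\label{two}
|\mathcal P_{kT}f(x)-\mathcal P_{kT}f(x')|\le Ce^{-ck^\vartheta}
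+2\cdot\mathbf 1_{\{U(x,x')>k/8\}}.
\end{equation}

Closed balls of $H^1$ are compact in $L^2$. By \eqref{Lyap}, the time averages
of the laws of the solution starting from $0$ give uniformly small mass to the
complements of large balls. Let $\mu$ be a weak limit point of these averages
in $L^2$. By Lemma \ref{Defect}, $\mathcal P_tf$ is $L^2$-continuous on every
ball of $H^1$ if $f\in C_b(L^2)$. So the Krylov--Bogolyubov argument applies
and $\mu$ is invariant. By lower semicontinuity,
$\int e^{c\V^2}\df\mu<\infty$.

We prove \eqref{rate}. We may assume $t\ge2T$ and $\V(x)\le e^{\gamma t/4}$,
since otherwise the estimate is trivial for suitable constants. Let
$k=\lfloor t/(2T)\rfloor$. By \eqref{Lyap}, $\V(u(t-kT))$ has Gaussian tails,
uniformly in such $x$ and $t$. We integrate \eqref{two} against the product of
the law of $u(t-kT)$ and $\mu$. The last term contributes at most
$C\exp(-ck^{2/p})$, and \eqref{rate} follows. If $\mu'$ is any invariant
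probability measure on $H^1$, then
$\int f\df\mu'=\int\mathcal P_tf\df\mu'\to\int f\df\mu$. Hence $\mu'=\mu$.

\emph{Step 4.} By \eqref{rate} and \eqref{Lyap}, we have
$\E f(u(t))\to\int f\df\mu$ for every $f$ of polynomial growth in $H^1$ which is
$L^2$-continuous on balls of $H^1$. This applies to $\Psi$, to $\|\cdot\|_4^4$
and to $\|P_n\cdot\|_{H^1}^2$. Taking expectations in \eqref{Ito}, we get
\[
\E\,\En(u(t))=e^{-2\gamma t}\En(x)
+\int_0^te^{-2\gamma(t-t')}\,\E\Psi(u(t'))\df t'
\to\frac1{2\gamma}\int\Psi\df\mu=\int\En\df\mu .
\]
The last equality follows by integrating the first one with respect to $\mu$.
Therefore
\[
\lim_{t\to\infty}\E\|(1-P_n)u(t)\|_{H^1}^2=\int\|(1-P_n)y\|_{H^1}^2\,\mu(\mathrm dy),
\]
and the right-hand side tends to zero as $n\to\infty$. The laws of $P_nu(t)$
converge for every $n$. Hence the law of $u(t)$ converges to $\mu$ weakly with
respect to the norm topology of $H^1$.
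\end{proof}

\appendix
\section{Heat kernel bounds and Strichartz estimates}

We state the linear estimates with the exponents of dimension three. Since $M$
is compact and the times are bounded, they also hold for $d\le2$.

\begin{Lemma}\label{Heat}
\begin{itemize}
\item[a)] The operators $e^{-sA}$ are contractions on every $L^q$. For $k\ge0$,
$1\le q\le q'\le\infty$ and $0<s\le1$,
\[
\|\nabla^ke^{-sA}f\|_{q'}\lesssim_k
s^{-\frac k2-\frac32(\frac1q-\frac1{q'})}\|f\|_q .
\]
\item[b)] The norms $\|A^{1/2}f\|_3$ and $\|f\|_3+\|\nabla f\|_3$ are
equivalent.
\item[c)] For $\psi\in C_c^\infty(\R)$, the operators $\psi(4^{-j}A)$, $j\ge0$,
are uniformly bounded on $L^3$.
\end{itemize}
\end{Lemma}

Part a) follows from the Gaussian bounds for the heat kernel of a closed
manifold and its derivatives. Part b) holds because $A^{1/2}$ is an invertible
elliptic pseudodifferential operator of order one \cite{See}. For c), see
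\cite{BGT}, Section 2, or \cite{BHW}, Section 5.

\begin{Lemma}\label{Semi}
For $j\ge0$, $f\in L^2$ and every interval $J$ with $|J|\le2^{-j}$,
\[
\|e^{-\im tA}\rho_jf\|_{L^4(J;L^3)}\lesssim\|\rho_jf\|_2,\qquad
\|e^{-\im tA}\rho_jf\|_{L^2(J;L^\infty)}\lesssim2^{j/2}\|\rho_jf\|_2 .
\]
\end{Lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\R)$. By \cite{BGT}, Lemma 2.5, there is $\alpha>0$
such that $e^{\im t\Delta}\psi(4^{-j}\Delta)$ maps $L^1$ to $L^\infty$ with norm
$\lesssim|t|^{-d/2}$ for $|t|\le\alpha2^{-j}$. By Lemma \ref{Heat} a), this
norm is also $\lesssim8^j$. The function $\min\{8^j,|t|^{-3/2}\}$ has integral
$O(2^j)$. So the $TT^*$ argument and Young's inequality give the second
estimate on intervals of length $\alpha2^{-j}$. By interpolation, the norm from
$L^{3/2}$ to $L^3$ is $\lesssim|t|^{-1/2}$. The Hardy--Littlewood--Sobolev
inequality then gives the first estimate on such intervals. A bounded number of
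them covers $J$.
\end{proof}

\end{document}
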